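# Very Sparse Random Projections Are Universal for Symmetric Problems in Data Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

Stable random projections [13] estimate the $l_\alpha$ norm of a data stream in small space. The projection depends on $\alpha$, and its very sparse version in [21] is justified only asymptotically, under conditions on the data. Two broader questions have guided the subject since [1]: which statistics of a stream can be estimated in small space, and can one projection serve them all?

Firstly, we prove that one fixed projection, with a single nonzero entry per coordinate, is universal. Call a problem *symmetric* if its answer depends only on the multiset of nonzero entries of the data. Suppose that some linear sketch or turnstile algorithm solves such a problem with $S$ bits, on vectors with at most $m$ nonzero entries in a universe of size at least of order $m^2$. Then the problem can be solved from $O(S^{10}\log m)$ counters of our projection. Neither the projection nor this bound depends otherwise on the problem, and no regularity of the data is assumed.

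Secondly, we determine the one-pass space complexity of estimating $\sum_i g(x_i)$ for every nonnegative function $g$ with $g(0)=0$. The answer is an explicit shortest-path quantity, up to factors polynomial in $1/\epsilon$ and the logarithm of the input parameters, and up to a constant factor in the accuracy $\epsilon$. The same projection, with logarithmically many nonzero entries per coordinate, attains it for all $g$. This completes the zero-one laws of [8, 9], which left the nearly periodic functions open, and it also gives the complexity of the functions that are not tractable.

# 1 Introduction

A random projection replaces a vector $x\in\mathbb Z^D$ by a short vector $v=\mathbf R^{\mathrm T}x$, where $\mathbf R$ is a random $D\times k$ matrix. We ask what is lost when $\mathbf R$ must be very sparse and must be chosen before the statistic of interest is known.

## 1.1 Data Streams and Pairwise Distances

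In the turnstile model, $x$ starts at zero and receives updates $x_i\leftarrow x_i+\Delta$ of either sign. A projection is maintained by adding $\Delta$ times the $i$th row of $\mathbf R$ to $v$, so the cost of an update is the number of nonzero entries in that row. Linearity also allows a distance between two data points to be estimated from the difference of their projections.

Indyk [13] used dense $\alpha$-stable matrices for the $l_\alpha$ norms, $0<\alpha\le2$. Li [21] replaced the stable entries by sparse Pareto entries and proved convergence to the stable law for sufficiently regular data. That paper left aside the non-asymptotic analysis of the sparse scheme.

## 1.2 Which Statistics Can Be Estimated?

Alon, Matias and Szegedy [1] raised the question of approximating general functions of the frequencies. Most later work concerns the *$g$-moment*

$$G(x)=\sum_{i=1}^D g(x_i). \tag{1}$$

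Braverman and Ostrovsky [9] characterized the increasing $g$ that can be handled in polylogarithmic space, and [7] treated decreasing $g$. Braverman, Chestnut, Woodruff and Yang [8] characterized subpolynomial space outside a class of *nearly periodic* functions. They gave a tractable member of that class and left its classification open. Pettie and Wang [26] obtained sketches for the characteristic exponents of Lévy processes, some of which are nearly periodic.

For norms, [6] determined the streaming complexity in the symmetric case up to polylogarithmic factors, and [3] characterized constant-size sketches by embeddings.

## 1.3 Which Projection to Use?

Nelson [24] asked which families of statistics admit a common sketch. Such *universal* sketches are known for several classes of moments [7, 10, 27] and for symmetric norms [6]. Each result uses the analytic form of its class.

At the other extreme, Li, Nguyen and Woodruff [22] showed that any turnstile algorithm that is correct on streams of unrestricted length can be replaced by a linear sketch. That sketch depends on the algorithm and may be dense. We show that, for symmetric problems, it can in turn be replaced by one explicit sparse projection. To our knowledge, this is the first universality theorem that makes no assumption on the form of the statistic.

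## 1.4 Paper Organization

Section 2 fixes the models and states the results. Section 3 proves universality. Section 4 gives the estimator and the lower bound for general moments, and Section 5 evaluates them on examples. Section 6 lists what remains open. The longer proofs are in the appendices.

# 2 Review of Linear Sketches and Summary of Main Results

The letters $C,c$ denote positive absolute constants.

The *profile* of a vector is the multiset of its nonzero entries. A *symmetric problem* specifies a collection of admissible profiles, each with at most $m$ elements, and a set of acceptable answers for each of them. A method has error $\delta$ in dimension $D$ if it gives an acceptable answer with probability at least $1-\delta$ for every $x\in\mathbb Z^D$ with an admissible profile. Moments, entropy, symmetric norms and quantiles of the nonzero frequencies all give symmetric problems, with any notion of approximation.

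We compare with two models. Random bits are free in both.

- A *linear sketch with $S$ bits* is a random triple $(H,L,\psi)$. Here $H$ is an abelian group with $|H|\le2^S$, the map $L:\mathbb Z^D\to H$ is a homomorphism, and $\psi$ is a possibly randomized decoder. The answer is $\psi(L(x))$. This includes real projections rounded to finite precision and applied to bounded data.
- A *turnstile algorithm with $S$ bits* is, as in [22], a probability distribution on deterministic automata with at most $2^S$ states that read updates $(i,\pm1)$. Its error guarantee must hold for every stream, of any length, whose final vector is admissible.

**The projection.** Fix positive integers $B,J,Q$. Independently for each coordinate $i$, choose a level $\ell_i\in\{0,\dots,J\}$ with $\mathbf{Pr}(\ell_i\ge j)=2^{-j}$, and independent uniform buckets $b_1(i),\dots,b_Q(i)\in\mathbb Z/B\mathbb Z$. Keep the counters

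$$v_{q,j,b}=\sum_{i:\ \ell_i=j,\ b_q(i)=b}x_i . \tag{2}$$

We call this projection $\mathbf R(B,J,Q)$. It has $k=Q(J+1)B$ counters, and each row of its matrix consists of $Q$ ones and otherwise zeros. The construction is familiar: it combines hashing [11] with geometric subsampling [14], and close relatives appear in [18, 27]. Our results concern how much it retains.

## 2.1 Universality

**Theorem 1** *Let $0<\eta<1$. Suppose a symmetric problem is solved with error $\delta$, in some dimension $D_0\ge m^2/\eta$, by a linear sketch or a turnstile algorithm with $S\ge1$ bits. Then in every dimension it can be solved with error $\delta+3\eta$ from the counters of $\mathbf R(B,J,1)$, provided*

$$B\ge CS^{10}/\eta,\qquad J\ge\log_2(m/\eta). \tag{3}$$

Thus each update changes one counter, and the problem may be chosen after the stream has passed. The theorem makes no claim about the running time of the decoder.

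## 2.2 The Space Complexity of All Moments

Let $g:\{-M,\dots,M\}\to[0,\infty)$ satisfy $g(0)=0$ and $g\not\equiv0$. The admissible vectors have at most $m$ nonzero entries, all in $[-M,M]$, where $2\le m\le D$. For $T>0$ and $0<|u|\le M$, put

$$w_T(u)=\max\left\{\frac{g(u)}{T},\frac1m\right\},\qquad \|z\|_T=\min\left\{\sum_j\sqrt{w_T(u_j)}\ :\ z=\sum_j\pm u_j\right\}\quad(z\in\mathbb Z). \tag{4}$$

The minimum is over finite sums with $0<|u_j|\le M$. The function $\|\cdot\|_T$ is even and subadditive, vanishes at $0$, and is nonincreasing in $T$. Define

$$\kappa_\epsilon=\max\left\{\frac{1}{\|u-u'\|_{g(u)}^2}\ :\ |u|,|u'|\le M,\quad g(u')<(1-\epsilon)g(u)\right\}. \tag{5}$$

So $\kappa_\epsilon$ is large when the value of $g$ can be changed substantially by a short sum of steps, each of which $g$ regards as small. Always $1\le\kappa_\epsilon\le m$, where the lower bound comes from $u'=0$. Write $\Lambda=\log(2DM)$.

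**Theorem 2** *Let $0<\epsilon\le1/10$.*

- *Every one-pass algorithm that estimates $G(x)$ within a factor $1\pm\epsilon$ with probability $3/4$ uses at least $c\,\epsilon\,\kappa_{4\epsilon}$ bits, even on streams of $O(m)$ updates.*
- *With probability $9/10$, $G(x)$ can be estimated within a factor $1\pm3\epsilon$ from $O(\kappa_\epsilon\epsilon^{-2}\Lambda^4)$ counters of $\mathbf R(B,J,Q)$, with $Q=O(\Lambda)$. Each counter has $O(\Lambda)$ bits.*

# 3 Very Sparse Projections Simulate All Linear Sketches

The first step is the reduction of [22], in a form suited to finite automata. Appendix A gives a short proof.

**Lemma 1** *A turnstile algorithm with $S$ bits can be replaced by a linear sketch with $S$ bits and the same error guarantee.*

After the coordinates are relabeled at random, a linear sketch computes $\sum_i x_ih_i$, where the $h_i$ are i.i.d. with some distribution $\mu$ on $H$. Denote the law of this sum by $P_{\mu,x}$. The distribution $\mu$ may have exponentially many atoms. The main step, proved in Appendix B, shows that polynomially many suffice.

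**Lemma 2** *Let $\mu$ be a probability distribution on an abelian group $H$ with $|H|\le2^S$, and let $S,K\ge1$ be integers. There is a random probability distribution $\tilde\mu$ on $H$, with at most $K$ atoms, such that for every integer vector $x$ of every length,*

$$\left\|\mathrm E\,P_{\tilde\mu,x}-P_{\mu,x}\right\|_1\le\frac{CS^{10}}{K}. \tag{6}$$

Sampling $K$ atoms from $\mu$ does not achieve this. For a sum of $m$ bounded integers, sampling moves the mean by about $m/\sqrt K$, whereas the standard deviation is about $\sqrt m$. We instead move mass only along additive relations among the atoms. Such a move preserves the mean in a sense that is meaningful in any abelian group.

The argument borrows the use of short cycles from graph sparsification [12] and the peeling of sparse layers from [20]. Related sparsifiers for codes and Cayley graphs [5, 19] preserve Laplacian quadratic forms. Here we need total variation distance, which we control through the diminishing entropy increments of independent sums [16].

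A distribution with few atoms can be assembled from the cells of (2).

**Lemma 3** *If $\tilde\mu$ has at most $B$ atoms, there are labels $a_{j,b}\in H$ such that the law of $a_{\ell_i,b_1(i)}$ is within total variation distance $2^{-J}$ of $\tilde\mu$.*

**Proof** Give each atom a capacity equal to its mass. Process the cells $(j,b)$ with $j<J$ in increasing order of $j$. Such a cell has probability $2^{-j-1}/B$. When it is reached, the total unused capacity is at least $2^{-j-1}$, so some atom has room for it. Label the cell with that atom and reduce the atom's capacity accordingly. The remaining cells have total probability $2^{-J}$ and may be labeled $0$. ∎

## 3.1 Proof of Theorem 1

By Lemma 1, we may start from a linear sketch $(H,L,\psi)$ in dimension $D_0$. Let $\mu$ be the law of $L(e_a)$, for $a$ uniform in $\{1,\dots,D_0\}$.

Fix an admissible $x$. Form $x'\in\mathbb Z^{D_0}$ by adding each nonzero entry of $x$ to an independent uniform position. The profile is unchanged except with probability $m^2/(2D_0)\le\eta$. Given the sketch, $L(x')$ has law $P_{\mu,x}$. Hence applying $\psi$ to a sample from $P_{\mu,x}$ has error at most $\delta+\eta$.

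Our decoder draws $(H,L,\psi)$, draws $\tilde\mu$ from Lemma 2 with $K=B$, and takes the labels from Lemma 3. It returns

$$\psi\Big(\sum_{j,b}v_{1,j,b}\,a_{j,b}\Big)=\psi\Big(\sum_i x_i\,a_{\ell_i,b_1(i)}\Big). \tag{7}$$

Given the labels, the group elements in the last sum are i.i.d. The law of that sum is therefore within total variation distance $m2^{-J}\le\eta$ of $P_{\tilde\mu,x}$. Averaging over $\tilde\mu$ and using (6) costs at most another $\eta$. ∎

Taking medians of independent copies gives a Johnson–Lindenstrauss type statement for every symmetric statistic.

**Corollary 1** *Let $f\ge0$ depend only on the profile. Suppose that, in each dimension $D$, a turnstile algorithm with $S(D)$ bits estimates $f$ on $\{-M,\dots,M\}^D$ within a factor $1\pm\epsilon$, with error $1/10$. Consider $n\ge2$ integer data points in dimension $D\ge2$ whose differences have entries in $[-M,M]$. Then $O(\log n)$ independent copies of $\mathbf R(B,J,1)$, each with $O(S(30D^2)^{10}\log D)$ counters, give the values of $f$ on all pairwise differences within $1\pm\epsilon$, with probability at least $1-1/n$.*

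In particular, every symmetric statistic with a polylogarithmic-space turnstile algorithm can be estimated with constant success probability from one polylogarithmic-size projection that has one nonzero entry per row.

## 3.2 Some Polynomial Overhead Is Necessary

Consider recovering the profile of a vector with $m$ nonzero entries in $\{1,\dots,100\}$. A random linear map modulo $101$ does this with $O(m\log D)$ bits.

If $Q=1$ and $k\le cm^2$, then two nonzero coordinates share a counter with probability at least $0.9$. Take the nonzero values independent and uniform, and condition on the hashing and on all values except those two. For each of the $199$ possible sums, a given answer is correct for at most two ordered pairs. The conditional success probability is thus below $0.04$.

Hence the exponent $10$ in (3) cannot be replaced by a number smaller than $2$.

# 4 Estimators and Lower Bounds for General Moments

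For moments, the polynomial overhead can be removed and the decoder is explicit.

## 4.1 The Estimator

The usual analysis of hashing uses the fact that a sum with random signs has size about the square root of the sum of squares. Up to a logarithm, this remains true for *any* even subadditive measure of size on the integers. That is why the projection need not know $g$.

**Lemma 4** *Let $\|\cdot\|$ be even and subadditive on $\mathbb Z$, with $\|0\|=0$. Let $z_1,\dots,z_m$ be integers in $[-M,M]$, and let $\sigma_l$ be independent uniform signs. With probability at least $1-\gamma$,*

$$\Big\|\sum_l\sigma_lz_l\Big\|^2\le2\log\left(\frac{4(2mM+1)}{\gamma}\right)\sum_l\|z_l\|^2. \tag{8}$$

**Proof** The sums $Y=\sum_{\sigma_l=1}z_l$ and $Y'=\sum_{\sigma_l=-1}z_l$ have the same law. Let $V=\sum_l\|z_l\|^2$, which we may assume positive. For each integer $a$, McDiarmid's inequality [23] gives

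$$\mathbf{Pr}\Big(\big|\,\|Y-a\|-\mathrm E\|Y-a\|\,\big|>t\Big)\le2e^{-2t^2/V},$$

and the same holds for $Y'$. Take a union bound over both sums and all $|a|\le mM$, with $t^2=\frac V2\log(4(2mM+1)/\gamma)$. Outside an event of probability $\gamma$, we have $\|Y-a\|\le\|Y'-a\|+2t$ for all such $a$. Now put $a=Y'$. ∎

We combine Lemma 4 with subsampling, in the manner of [2, 14]. Let $U>0$ be a guess for $G(x)$, and put

$$\theta=10^{-4}\epsilon^2U,\qquad T_j=2^{-j-1}\theta.$$

For $0<t\le\theta$, let $j(t)$ be the largest $j\in\{0,\dots,J\}$ with $t\le2^{-j}\theta$. For $t>\theta$, let $j(t)=0$. The estimator has three steps.

- For each $j$, each $i$ with $\ell_i\ge j$, and each $q\le Q$, compute
$$y_q=\sum_{j'\ge j}\left(v_{q,j',b_q(i)}-v_{q,j',b_q(i)+1}\right). \tag{9}$$
Let $\hat x_{i,j}$ be an integer in $[-M,M]$ such that $\|\hat x_{i,j}-y_q\|_{T_j}\le\frac13\kappa_\epsilon^{-1/2}$ for more than half of the $q$. If there is none, use $0$.
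- Compute
$$\hat G_U=\sum_i\int_{T_J}^\infty2^{j(t)}\,\mathbf 1\left\{\ell_i\ge j(t)\ \text{ and }\ g(\hat x_{i,j(t)})>t\right\}dt. \tag{10}$$
- Let $U$ run, in decreasing order, through the integer powers of two that lie in $[g(u),2m\,g(u)]$ for some $u$ with $g(u)>0$. Return the first $\hat G_U$ that is at least $U/4$. If there is none, return $0$.

**Lemma 5** *Let $0<\epsilon\le1/10$, $J=\lceil\log_2m\rceil$, $Q\ge C\Lambda$ and $B\ge C\kappa_\epsilon\epsilon^{-2}\Lambda^2$. With probability at least $9/10$, the returned value is within a factor $1\pm3\epsilon$ of $G(x)$.*

The proof is in Appendix C. The distances (4) are shortest-path distances, so decoding takes polynomially many operations in $D,M,B,Q$, given a table of $g$.

The randomness is also inexpensive. The proof needs only pairwise independent levels. Each event involving a bucket function concerns the single running sum (9), so Nisan's generator [25] can supply that function from a polylogarithmic seed, as in [13].

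## 4.2 The Lower Bound

**Lemma 6** *Let $0<\epsilon\le1/10$. A one-pass algorithm that estimates $G(x)$ within $1\pm\epsilon$, with probability $3/4$, on streams of $O(m)$ updates with an admissible final vector uses at least $c\,\epsilon\,\kappa_{4\epsilon}$ bits. It may use both fresh coins and a free read-only random string.*

The proof, in Appendix D, adapts the Hellinger method for multiparty disjointness [4, 15]. There is one player for each step $u_j$ of a shortest path in (4), and the players receive unequal shares of the coordinates.

Lemmas 5 and 6 together prove Theorem 2. They also give the following comparison, which does not mention $\kappa_\epsilon$.

**Corollary 2** *Let $\epsilon\le1/40$. If any one-pass algorithm estimates the $g$-moment within $1\pm\epsilon$ using $S$ bits, then $O(S\epsilon^{-3}\Lambda^4)$ counters of the projection (2) estimate it within $1\pm12\epsilon$.*

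# 5 Comparing Moments

Take $D$ and $M$ polynomial in $m$. By Theorem 2, the $g$-moment can be estimated in polylogarithmic space for every fixed $\epsilon$ if and only if $\kappa_\epsilon$ is polylogarithmic for every fixed $\epsilon$. The same equivalence holds for subpolynomial space, and when $1/\epsilon$ grows at the corresponding rate. No function is excluded.

The quantity (5) is often easy to evaluate.

**Corollary 3** *Let $|\cdot|_*$ be even and subadditive on $\mathbb Z$, with $|0|_*=0$, and let $g(u)=|u|_*^\alpha$.*

- *If $0<\alpha\le2$, then $\kappa_\epsilon\le4/\epsilon^2$.*
- *If $\alpha>2$, then $\kappa_\epsilon\le(\alpha/\epsilon)^2m^{1-2/\alpha}$.*
- *Let $\alpha>2$ and $t=\lfloor m^{1/\alpha}\rfloor$. If some $u$ has $|tu|\le M$ and $|tu|_*=t|u|_*>0$, then $\kappa_\epsilon\ge t^{\alpha-2}$.*

**Proof** If $\alpha\le2$, then $\sqrt g$ is subadditive, so $\|z\|_T\ge\sqrt{g(z)/T}$. Every pair in (5) satisfies $\sqrt{g(u-u')}\ge\frac\epsilon2\sqrt{g(u)}$.

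If $\alpha>2$, bounding the maximum in (4) below by a weighted geometric mean gives $\|z\|_T\ge|z|_*T^{-1/\alpha}m^{1/\alpha-1/2}$. Every pair in (5) satisfies $|u-u'|_*\ge(\epsilon/\alpha)|u|_*$.

For the last claim, use the pair $(tu,0)$ and $t$ steps equal to $u$. Each step has weight $t^{-\alpha}$. ∎

Table 1: The order of $\kappa_\epsilon$ for fixed $\epsilon\le1/2$, fixed $\alpha$ and $M\ge2m$. Here $\varphi$ is irrational, and $\nu(u)$ is the exponent of $2$ in $u$.

| $g(u)$ for $u\ne0$ | $\kappa_\epsilon$ |
|---|---|
| $\lvert u\rvert^\alpha$, $0\le\alpha\le2$ | $1$ |
| $\lvert u\rvert^\alpha$, $\alpha>2$ | $m^{1-2/\alpha}$ |
| $2^{-\alpha\nu(u)}$, $\alpha>0$ | $1$ |
| $\mathrm{dist}(\varphi u,\mathbb Z)^\alpha$, $0<\alpha\le2$ | $1$ |
| $\mathrm{dist}(\varphi u,\mathbb Z)^\alpha$, $\alpha>2$ | $m^{1-2/\alpha}$ |
| $u^2(2+(-1)^u)$ | $m$ |

The first two rows recover the known behavior of the frequency moments [4, 13, 14]. In the third row, $\sqrt g$ is subadditive for every $\alpha$; the case $\alpha=1$ is the nearly periodic example of [8]. For the fifth row, Dirichlet's theorem supplies $1\le u\le2t$ with $\mathrm{dist}(\varphi u,\mathbb Z)\le1/(2t)$. For the last row, take an even $u\ge\sqrt m$ and $u'=u-1$.

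Thus nearly periodic behavior is compatible both with tractability and with every polynomial complexity exponent between $0$ and $1$.

# 6 Conclusion

For symmetric problems, a projection need not be dense and need not be designed for the statistic. One fixed projection with a single nonzero entry per row is optimal up to a polynomial. With logarithmically many nonzero entries per row, it is nearly optimal for every moment, and (5) gives the required size.

Several questions remain. The best exponent in Theorem 1 lies between $2$ and $10$, and we do not know whether logarithmic row sparsity allows nearly linear overhead for all symmetric problems. We have not removed the hypothesis $D_0\ge m^2/\eta$. For nonlinear algorithms, Theorem 1 assumes unrestricted stream length; [17] shows that such assumptions matter in general reductions to linear sketches. Finally, the bounds in Theorem 2 differ by powers of $\epsilon$ and $\Lambda$.

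# A Proof of Lemma 1

There are finitely many transition tables on $2^S$ states. Let $\Omega$ be the disjoint union of their state sets. A stream $\omega$ acts on $\Omega$, and we write the action on the right. The *sum* of a stream is its final vector.

Among streams of sum zero, choose $e$ whose action has the smallest image. Repeating $e$ if necessary, we may assume that its action is idempotent. For any stream $\omega$, define a map $\pi_\omega$ on $\Omega e$ by $z\pi_\omega=z\omega e$.

Let $\bar\omega$ be a stream with the opposite sum. Then $e\omega e\bar\omega e$ has sum zero, so minimality forces $\pi_\omega$ to be a permutation of $\Omega e$. Since $\pi_\omega\pi_{\omega'}=\pi_{\omega e\omega'}$, these permutations form a finite group.

Let $\mathcal G_x$ be the set of permutations that arise from streams of sum $x$. Then $\mathcal G_0$ is a subgroup. If $\omega$ and $\omega'$ both have sum $x$, then

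$$\pi_\omega^{-1}\pi_{\omega'}=(\pi_{\bar\omega}\pi_\omega)^{-1}(\pi_{\bar\omega}\pi_{\omega'})\in\mathcal G_0 .$$

The same argument applies on the other side. Hence $\mathcal G_x=\pi_\omega\mathcal G_0=\mathcal G_0\pi_\omega$ and $\mathcal G_x\mathcal G_y=\mathcal G_{x+y}$. It follows that $\mathbb Z^D$ acts on the $\mathcal G_0$-orbits in $\Omega e$ by $O\mapsto O\mathcal G_x$.

Draw an automaton from the algorithm. Let $z_0$ be its initial state and put $O_0=z_0e\mathcal G_0$. Let $H$ be the quotient of $\mathbb Z^D$ by the stabilizer of $O_0$, and let $L$ be the quotient map. The distinct sets $O_0\mathcal G_x$ are disjoint sets of states of this automaton, so $|H|\le2^S$. Given $L(x)$, the decoder returns the output of a uniform state in $O_0\mathcal G_x$.

Choose a uniform element of $\mathcal G_x$ and a stream $\omega$ of sum $x$ that represents it. The state reached after $e\omega e$ is uniform in $O_0\mathcal G_x$. This random stream has sum $x$ and is independent of the automaton drawn. The error guarantee is therefore inherited. ∎

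# B Proof of Lemma 2

Products of signed measures on $H$ denote convolutions, and $\|\cdot\|$ is the $\ell_1$ norm. Write $[a]$ for the point mass at $a$, and $1=[0]$. For an integer $u$, let $\nu^{(u)}$ be the image of $\nu$ under $h\mapsto uh$. Thus

$$P_{\mu,x}=\prod_i\mu^{(x_i)}.$$

For a probability distribution $p$, put $|a|_p=\|([a]-1)p\|$. This is an even subadditive function of $a\in H$.

**Step 1: most summands have little effect on the law.** We claim that, for any $\mu$ and $x$, the indices can be partitioned into six possibly empty sets $A_1,\dots,A_6$ as follows. Put $p_s=\prod_{l\in A_s}\mu^{(x_l)}$. There are numbers $\Delta_i\ge0$ such that

$$\sum_i\Delta_i\le5S,\qquad \mathrm E_{h,h'\sim\mu}\,|x_i(h-h')|_{p_s}^2\le8\Delta_i\quad\text{whenever } i\notin A_s. \tag{11}$$

Let $Y_A=\sum_{l\in A}x_lh_l$, and let $f(A)\le S\log2$ be its entropy in nats. For $i\notin A$,

$$f(A\cup\{i\})-f(A)=I(h_i;\,Y_A+x_ih_i). \tag{12}$$

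By data processing, this increment is nonincreasing in $A$.

Choose the partition to maximize $\sum_sf(A_s)$. For $i\in A_s$, put $\Delta_i=f(A_s)-f(A_s\setminus\{i\})$. Diminishing increments give $\sum_{i\in A_s}\Delta_i\le f(A_s)$, so $\sum_i\Delta_i\le6S\log2\le5S$.

If $i\notin A_s$, moving $i$ into $A_s$ cannot improve the partition. Therefore $I(h_i;Y_{A_s}+x_ih_i)\le\Delta_i$. Pinsker's inequality then gives

$$\mathrm E_h\left\|[x_ih]p_s-\mu^{(x_i)}p_s\right\|^2\le2\Delta_i,$$

and the triangle inequality yields (11).

**Step 2: an additive relation has a second-order effect.** A *relation* is a nonzero function $\zeta:H\to\{-1,0,1\}$ such that

$$\sum_h\zeta(h)=0,\qquad\sum_h\zeta(h)h=0.$$

We regard $\zeta$ as a signed measure. For any integer $u$, any $h_0\in H$, and any probability distributions $p,p'$, we claim that

$$\|\zeta^{(u)}pp'\|\le\Big(\sum_{h\in\operatorname{supp}\zeta}|u(h-h_0)|_p\Big)\Big(\sum_{h\in\operatorname{supp}\zeta}|u(h-h_0)|_{p'}\Big). \tag{13}$$

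For elements $a_1,\dots,a_d$ with partial sums $s_0=0,s_1,\dots,s_d$, telescoping gives

$$\sum_l([a_l]-1)=[s_d]-1-\sum_l([s_{l-1}]-1)([a_l]-1). \tag{14}$$

After multiplication by $pp'$, the last sum has norm at most

$$\sum_l|s_{l-1}|_p\,|a_l|_{p'}\le\Big(\sum_l|a_l|_p\Big)\Big(\sum_l|a_l|_{p'}\Big).$$

Apply (14) to the elements $u(h-h_0)$ with $\zeta(h)=1$, and again to those with $\zeta(h)=-1$. The two lists have the same length and the same sum. On subtracting, the terms $[s_d]-1$ cancel and the left side becomes $[-uh_0]\zeta^{(u)}$. This proves (13).

**Step 3: a large support contains a relation of small weight.** Call a set *free* if it supports no relation. Distinct subsets of a free set differ in their cardinality or in their sum. A free set of size $d$ therefore satisfies

$$2^d\le(d+1)2^S\le2^{d/2+1+S}.$$

So it has fewer than $r=2S+3$ elements.

Suppose $\mu$ has $N\ge4r$ atoms. List them in nonincreasing order of mass, and insert each into the first of the layers $F_1,F_2,\dots$ that remains free after the insertion. The number $t$ of nonempty layers is at least $N/r\ge4$.

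If $h$ lies in a layer later than $F_s$, then there is a relation with coefficient $1$ at $h$ whose other atoms lie in $F_s$ and precede $h$ in the list. Consequently, for every $h_0\in H$,

$$h-h_0=\sum_{h'}\pm(h'-h_0), \tag{15}$$

where the sum has fewer than $r$ distinct terms, with $h'\in F_s$ and $\mu(h')\ge\mu(h)$.

Choose $h^*\in F_t$, and let $\zeta$ be such a relation between $h^*$ and $F_{t-1}$. Put $w=\mu(h^*)$. The support of $\zeta$ has at most $r$ atoms, each of mass at least $w$. Thus

$$\mu_\tau=\mu+\tau\zeta$$

is a probability distribution for $|\tau|\le w$. It agrees with $\mu$ on $F_1,\dots,F_{t-2}$.

Let $|\cdot|$ be any nonnegative even subadditive function on $H$. For $h\in\operatorname{supp}\zeta$ and $s\le t-2$, equation (15) and the Cauchy–Schwarz inequality give

$$w|h-h_0|^2\le r\sum_{h'\in F_s}\mu_\tau(h')|h'-h_0|^2 .$$

Average over the $t-2\ge N/(2r)$ choices of $s$. Since $\zeta$ has at most $r$ atoms, we obtain

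$$w\Big(\sum_{h\in\operatorname{supp}\zeta}|h-h_0|\Big)^2\le\frac{2r^4}{N}\,\mathrm E_{h'\sim\mu_\tau}|h'-h_0|^2. \tag{16}$$

Note that $\zeta$ and $w$ depend only on $\mu$, and not on $x$.

**Step 4: the cost of one move.** Fix $x$ and $|\tau|\le w$, and apply Step 1 to $\mu_\tau$. Suppose $i\notin A_s\cup A_{s'}$. Use (13) with $u=x_i$, and then (16) with the functions $a\mapsto|x_ia|_{p_s}$ and $a\mapsto|x_ia|_{p_{s'}}$. Apply the arithmetic–geometric mean inequality and average over $h_0\sim\mu_\tau$. By (11),

$$w\,\|\zeta^{(x_i)}p_sp_{s'}\|\le\frac{16r^4}{N}\Delta_i. \tag{17}$$

Now

$$\frac{d^2}{d\tau^2}P_{\mu_\tau,x}=\sum_{i\ne j}\zeta^{(x_i)}\zeta^{(x_j)}\prod_{l\ne i,j}\mu_\tau^{(x_l)} .$$

For each pair $i,j$, at least four of the six parts contain neither index. Group two of those parts with $\zeta^{(x_i)}$ and two with $\zeta^{(x_j)}$. The remaining factors are probability distributions. Hence (17) gives

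$$w^2\left\|\frac{d^2}{d\tau^2}P_{\mu_\tau,x}\right\|\le\Big(\frac{16r^4}{N}\sum_i\Delta_i\Big)^2\le\Big(\frac{80r^4S}{N}\Big)^2 .$$

This bound holds for every $|\tau|\le w$. By Taylor's formula, and since $r\le5S$,

$$\left\|\tfrac12P_{\mu+w\zeta,x}+\tfrac12P_{\mu-w\zeta,x}-P_{\mu,x}\right\|\le\frac{C_1S^{10}}{N^2} \tag{18}$$

for an absolute constant $C_1$.

**Step 5: iteration.** If $K<4r$, then (6) is trivial for large $C$. Otherwise, while the current distribution has more than $K$ atoms, construct $\zeta$ and $w$ from it and replace it by $\mu+w\zeta$ or $\mu-w\zeta$, with equal probabilities.

The support never grows, and the second choice removes $h^*$. The process therefore stops almost surely, at a distribution $\tilde\mu$ with at most $K$ atoms. For each $N$, the expected number of moves made while there are exactly $N$ atoms is at most $2$. Telescoping (18) and using bounded convergence,

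$$\|\mathrm E\,P_{\tilde\mu,x}-P_{\mu,x}\|\le2\sum_{N>K}\frac{C_1S^{10}}{N^2}\le\frac{2C_1S^{10}}{K}.$$

The process does not involve $x$, so this proves the lemma. ∎

# C Proof of Lemma 5

Write $G=G(x)$ and $\kappa=\kappa_\epsilon$.

**Recovering the coordinates.** By Markov's inequality, with probability at least $0.99$,

$$\sum_{i:\ell_i\ge j}g(x_i)\le100(J+1)2^{-j}G\quad\text{for all } j\le J.$$

Condition on levels with this property. Since $\|u\|_T^2\le g(u)/T+1/m$ for $u\ne0$, every guess $U\ge G$ satisfies

$$\sum_{i:\ell_i\ge j}\|x_i\|_{T_j}^2\le1+\frac{200(J+1)G}{\theta}=O(\Lambda\epsilon^{-2}). \tag{19}$$

Fix such a $U$, a level $j$, and a coordinate $i$ with $\ell_i\ge j$. Let $I$ be the set of $l\ne i$ with $\ell_l\ge j$ and $b_q(l)\in\{b_q(i),b_q(i)+1\}$. Given $I$, the error $y_q-x_i$ is a sum of the $x_l$, $l\in I$, with independent uniform signs. Each eligible $l$ belongs to $I$ with probability $2/B$.

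By (19), Markov's inequality and Lemma 4, with probability at least $0.9$,

$$\|y_q-x_i\|_{T_j}^2\le O\left(\frac{\Lambda^2}{\epsilon^2B}\right)\le\frac1{9\kappa}.$$

There are $O(M\log m)$ guesses. Apply Hoeffding's inequality over $q$, and a union bound over $(U,j,i)$. With probability at least $0.99$, the displayed bound holds for a majority of the $q$ in every case.

Then $x_i$ itself is a valid choice for $\hat x_{i,j}$. Since two majorities intersect, any valid choice satisfies

$$\|\hat x_{i,j}-x_i\|_{T_j}\le\tfrac23\kappa^{-1/2}. \tag{20}$$

Suppose one of $g(x_i)$ and $g(\hat x_{i,j})$ is at least $T_j$. By (5), (20) and the monotonicity of $\|\cdot\|_T$ in $T$, the other is at least $1-\epsilon$ times as large. Thus for $t\ge T_j$,

$$\mathbf 1\{(1-\epsilon)g(x_i)>t\}\le\mathbf 1\{g(\hat x_{i,j})>t\}\le\mathbf 1\{g(x_i)/(1-\epsilon)>t\}. \tag{21}$$

**Estimating the sum.** Let $W_U(\lambda)$ be the expression (10) with $g(\hat x_{i,j(t)})$ replaced by $\lambda g(x_i)$. We have $t\ge T_{j(t)}$ throughout the range of integration. So (21) gives

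$$W_U(1-\epsilon)\le\hat G_U\le W_U\big(1/(1-\epsilon)\big)\quad\text{for all guesses } U\ge G. \tag{22}$$

We now estimate $W_U(\lambda)$ without conditioning on the levels. Since $mT_J\le\theta/2$,

$$\lambda G-\theta/2\le\mathrm E\,W_U(\lambda)\le\lambda G .$$

For $s\le t$, the covariance of $2^{j(s)}\mathbf 1\{\ell_i\ge j(s)\}$ and $2^{j(t)}\mathbf 1\{\ell_i\ge j(t)\}$ equals $2^{j(t)}-1$. Also $t(2^{j(t)}-1)\le\theta$. Therefore

$$\mathrm{Var}\,W_U(\lambda)\le2\sum_i\int_0^{\lambda g(x_i)}t\,(2^{j(t)}-1)\,dt\le2\theta\lambda G. \tag{23}$$

If $G=0$, then (22) shows that the output is $0$. Suppose $G>0$, and note that $\lambda\le10/9$ in (22).

- For $U\ge8G$, Chebyshev's inequality bounds the probability that $W_U(1/(1-\epsilon))\ge U/4$ by $10^{-3}G/U$. These bounds sum to less than $10^{-3}$.
- At most three guesses satisfy $G\le U<8G$. For each of them, each of the two variables in (22) is within $\epsilon G$ of its mean except with probability $0.002$. When this holds, $\hat G_U$ is within a factor $1\pm3\epsilon$ of $G$.

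The power of two $U^*\in[G,2G)$ is a guess, because $\max_ig(x_i)\le G\le m\max_ig(x_i)$. On the good events, $\hat G_{U^*}\ge0.7G\ge U^*/4$. The scan therefore stops at a guess in $[G,8G)$ and returns an accurate value. The total failure probability is below $1/10$. ∎

# D Proof of Lemma 6

Choose $u,u'$ attaining $\kappa=\kappa_{4\epsilon}$, and put $T=g(u)$. Take an optimal representation $u-u'=\sum_{j=1}^t\sigma_ju_j$ in (4), with signs $\sigma_j$. Define

$$w_j=w_T(u_j),\qquad\rho=\sum_j\sqrt{w_j}=\kappa^{-1/2},\qquad Z=\sum_j\frac1{\sqrt{w_j}},$$

$$\pi_j=\frac1{Z\sqrt{w_j}},\qquad N=\left\lceil\frac{\epsilon Z}{2\rho}\right\rceil .$$

Since $w_j\ge1/m$ and $\rho\le1$, we have $t\le\sqrt m$ and $Z/\rho\le m$. In particular, $N\le m$.

**A reference stream.** Give each coordinate $i\le N$ an independent owner $o_i$, with $\mathbf{Pr}(o_i=j)=\pi_j$, and an independent fair bit $\beta_i$. The stream has $t$ phases. Phase $j$ adds $u_j$ to the coordinates with $o_i=j$ and $\beta_i=1$, in increasing order of $i$.

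Let $z_j$ be the $S$-bit state after phase $j$, and let $\omega$ be the read-only random string. Given $(\omega,o,z_{j-1})$, the bits owned by $j$ are independent. Their mutual informations with $z_j$ therefore sum to at most $S\log2$.

Now choose $i$ uniformly from $\{1,\dots,N\}$, and condition on $i$, $\omega$ and the owners of the other coordinates. For $b\in\{0,1\}$, let $K_j^b(z,\cdot)$ be the law of $z_j$, given $z_{j-1}=z$, when coordinate $i$ receives $bu_j$ in phase $j$ and the other coordinates are updated as before.

For $\mathbf b\in\{0,1\}^t$, let $P_{\mathbf b}$ be the law of the Markov chain with kernels $K_j^{b_j}$. We include the conditioned variables in this law. Put

$$\mathsf h_j^2=\sum_{z}\left(\sqrt{K_j^0(z_{j-1},z)}-\sqrt{K_j^1(z_{j-1},z)}\right)^2 .$$

When $o_i=j$ in the reference stream, $z_{j-1}$ has the same law as under $P_{\mathbf 0}$. The conditional information between $\beta_i$ and $z_j$ is then the Jensen–Shannon divergence of the two kernels. This is at least $\mathsf h_j^2/4$, because relative entropy dominates squared Hellinger distance. Consequently

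$$N\pi_j\,\mathrm E_{\mathbf 0}\mathsf h_j^2\le4S\log2\le3S .$$

Since $N\pi_j\ge\epsilon/(2\rho\sqrt{w_j})$, we obtain

$$\Theta:=\sum_j\mathrm E_{\mathbf 0}\mathsf h_j^2\le\frac{6S\rho^2}{\epsilon}=\frac{6S}{\epsilon\kappa}. \tag{24}$$

**Changing several phases at once.** Fix $\mathbf b$. Under $P_{\mathbf 0}$, put

$$\xi_j=\sqrt{K_j^{b_j}(z_{j-1},z_j)\big/K_j^0(z_{j-1},z_j)}-1 .$$

Given the past, $\xi_j$ has mean $-b_j\mathsf h_j^2/2$ and second moment at most $\mathsf h_j^2$. Orthogonality of martingale differences gives

$$\mathrm E_{\mathbf 0}\sum_j\xi_j^2\le\Theta,\qquad\mathrm E_{\mathbf 0}\Big|\sum_j\xi_j\Big|\le\sqrt\Theta+\Theta/2 .$$

If $\sum_j\xi_j^2\le1/4$, the inequality $\log(1+\xi)\ge\xi-\xi^2$ for $|\xi|\le1/2$ shows that

$$\prod_j(1+\xi_j)^2\ge1+2\sum_j\xi_j-2\sum_j\xi_j^2 .$$

In every case, then,

$$\Big(1-\prod_j(1+\xi_j)^2\Big)_+\le2\Big|\sum_j\xi_j\Big|+4\sum_j\xi_j^2 .$$

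The expectation of the left side is the total variation distance. Hence

$$d_{\mathrm{TV}}(P_{\mathbf 0},P_{\mathbf b})\le2\sqrt\Theta+5\Theta. \tag{25}$$

**Two inputs that must be distinguished.** Let $b_j^\pm=\mathbf 1\{\sigma_j=\pm1\}$. Run the stream with pattern $\mathbf b^+$ or $\mathbf b^-$. In either case, finish by adding $u'-\sum_jb_j^-u_j$ to coordinate $i$. Its final value is $u$ in the first case and $u'$ in the second. Both final vectors are admissible, and there are at most $N+t+1=O(m)$ updates.

The expected contribution of the other coordinates to $G$ is at most

$$\frac{N-1}{2}\sum_j\pi_jw_jT=\frac{(N-1)\rho T}{2Z}\le\frac{\epsilon T}{4}.$$

So this contribution exceeds $\epsilon T$ with probability at most $1/4$.

Consider the event that the algorithm's output is at least $(1-\epsilon)T$. In the first case $G\ge T$, and the event has probability at least $3/4$. In the second case, $G<(1-3\epsilon)T$ with probability at least $3/4$, and the event has probability at most $1/2$.

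The final update is the same function of $i$ in both cases. Thus $d_{\mathrm{TV}}(P_{\mathbf b^+},P_{\mathbf b^-})\ge1/4$. By (25), $\Theta$ is bounded below by an absolute constant, and (24) gives $S\ge c\,\epsilon\kappa$. ∎
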